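\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BV}{\mathbb{V}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
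\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Mct}{\mathcal{M}^{\mathrm{ct}}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\DR}{\mathrm{DR}}

\begin{document}
\title[Tautological relations for curves of compact type]{Infinite generation of tautological relations for the moduli of curves of compact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every genus $g\geq 4$ the tautological relations in the cohomology of the moduli spaces of pointed curves of compact type are not finitely generated, even modulo the $3$-spin relations. Thus no finite list of extra relations completes Pixton's conjectural presentation of these cohomology rings. The new relations come from a study of the Higgs complex along curves with four elliptic tails.
\end{abstract}

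\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview and motivation}
All varieties and stacks in this paper are defined over $\BC$.

Let $\Mct_{g,n}$ be the moduli space of stable $n$-pointed curves of genus $g$ whose dual graph is a tree. Its tautological cohomology ring is the image of the \emph{strata algebra} $\sS_{g,n}$. This $\BQ$-algebra has a basis of stable trees decorated by monomials in the $\psi$ and $\kappa$ classes \cite{GP,Pix,CLS}. Describing the ring amounts to describing the ideal of \emph{relations}
\[
\sI_{g,n}=\ker\big(\sS_{g,n}\to H^*(\Mct_{g,n},\BQ)\big).
\]

In low genus, a few relations produce all the others under multiplication and under the gluing and forgetful maps. Besides the boundary expressions for the $\psi$ and $\kappa$ classes, one needs only the WDVV relation in genus $0$ \cite{Keel}, and in addition Getzler's relation in genus $1$ \cite{Get,Pet1,CLS}. For arbitrary genus, Pixton \cite{Pix} defined an explicit ideal $\sP_{g,n}$, now called the ideal of \emph{$3$-spin relations}. Its elements vanish in cohomology \cite{PPZ} and in the Chow ring \cite{Janda}. The compact type version of Pixton's conjecture, as formulated in \cite[Section 1.3]{CLS}, predicts that $\sP_{g,n}=\sI_{g,n}$. Canning, Larson and Schmitt \cite{CLS} verified this in several cases, including $\Mct_6$, $\Mct_{5,2}$ and $\Mct_7$.

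For stable curves, relations outside the $3$-spin ideal have recently appeared. Canning, Kong, Pandharipande, Petersen, Pixton and Schmitt \cite{CKP} found one in the cohomology of $\Mbar_{2,14}$ and propagated it to higher genus. Its graphs all contain cycles, so it gives nothing on compact type. Kong \cite{Kong} derived from it a conditional counterexample in the Chow ring of $\Mbar_{4,27}$, and a Chow counterexample in genus $10^{60}$ proposed by OpenAI is reported in \cite[Section 1.1]{CKP}. Individual examples leave open the possibility that the conjecture only needs a correction.

\begin{question}\label{Q}
Fix $g$. Is there a finite set of relations which, together with the $3$-spin relations, generates $\sI_{g,n}$ for all $n$?
\end{question}

Pixton's conjecture says that the empty set suffices. The short form of our result is as follows.

\begin{thm}\label{thm0}
The answer to Question \ref{Q} is negative for every $g\geq 4$.
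\end{thm}

The finite set may contain relations of any genus, and every tautological operation may be applied to them. Theorem \ref{thm1} makes this precise and also covers unpointed curves.

\subsection{Systems of relations}
For a stable tree $\Gamma$, let $\xi_\Gamma\colon\prod_v\Mct_{g(v),n(v)}\to\Mct_{g,n}$ be the gluing map. By a \emph{system of relations} we mean a collection of ideals $\sJ_{g,n}\subset\sI_{g,n}$ which is preserved by relabelling the markings and by pullback and pushforward along forgetful maps, and which satisfies
\[
\xi_{\Gamma*}\sJ_\Gamma\subset\sJ_{g,n},\qquad \xi_\Gamma^*\sJ_{g,n}\subset\sJ_\Gamma,
\]
where
\[
\sJ_\Gamma=\sum_v\ \sJ_{g(v),n(v)}\otimes\bigotimes_{v'\neq v}\sS_{g(v'),n(v')}.
\]

\begin{thm}\label{thm1}
For every positive integer $K$ there is a system of relations $\sJ$ such that:
\begin{enumerate}
\item[(a)] $\sJ$ contains all $3$-spin relations, and $\sJ_{g,n}=\sI_{g,n}$ whenever $2g+n\leq K$;
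\item[(b)] $\sJ_{g,n}\neq\sI_{g,n}$ for all but finitely many pairs $(g,n)$ with $g\geq4$ and $n\geq0$.
\end{enumerate}
\end{thm}

Any finite set of relations lies in the range $2g+n\leq K$ for some $K$, so Theorem \ref{thm1} implies Theorem \ref{thm0}.

\subsection{Cycles with symplectic coefficients}\label{sec0.3}
Fix an elliptic curve $E$, and put
\[
V=H^1(E^4,\BC)=V_1\oplus V_2\oplus V_3\oplus V_4,
\]
\[
H=\prod_{i=1}^4\Sp(V_i)\ \subset\ \widetilde H=H\rtimes S_4\ \subset\ G=\Sp(V).
\]
Let $\fh\subset\fg$ be the Lie algebras of $H\subset G$, and let $\CU=U(\fg)/U(\fg)\fh$. The space $\CU^H$ is the algebra of invariant differential operators on $G/H$. It acts on $W^H$ for every representation $W$ of $G$.

Choose distinct points $x_1^\circ=0$, $x_2^\circ=1$, $x_3^\circ$, $x_4^\circ$ of $\BC$ forming a set with no affine symmetry. Mark $\infty\in\BP^1$ and attach an elliptic tail at each $x_i^\circ$. As the tails vary we obtain a closed substack
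\[
Z\simeq\mathcal M_{1,1}^4\ \subset\ X:=\Mct_{4,1}
\]
of codimension $6$. Let $\BV$ be the local system on $X$ given by the first cohomology of the curves. The invariant sections of $\BV^{\otimes m}$ on $Z$ form the space $(V^{\otimes m})^H$, so there is a Gysin map
\[
\cl\colon (V^{\otimes m})^H\to H^{12}(X,\BV^{\otimes m}).
\]

\begin{thm}\label{thm2}
There is a nonzero operator $D\in\CU^{\widetilde H}$ such that $\cl(Du)=0$ for all $m$ and all $u\in(V^{\otimes m})^H$.
\end{thm}

Theorem \ref{thm1} is proved in three stages. (i) We attach a tensor to each element of $\sS_{4,n}$ by integrating over a fibre of the Torelli map. For the consequences of finitely many relations and of the $3$-spin relations, these tensors are built from a bounded list of representations of symplectic subgroups of $G$. (ii) We prove Theorem \ref{thm2} by a dimension count for a Koszul complex on $(\BP^1)^4$. (iii) We show that the image of $D$ is not built from any such list.

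Tautological classes with symplectic coefficients were studied by Petersen \cite{Pet2} and Petersen--Tavakol--Yin \cite{PTY}; the genus $2$ analogue of $\cl$ is central to \cite{Pet2}. Stage (i) is close in spirit to \cite{CKP}, where a relation is separated from the $3$-spin ideal by representation theory and the homology of a closed substack. The use of Koszul complexes in stage (ii) goes back to Green \cite{Green} and Nori \cite{Nori}. For related vanishing results on locally symmetric spaces, see \cite[Chapter VI]{FC} and \cite{KO}.

\section{Relations of bounded level}\label{Sec1}

We fix $K$, construct the system $\sJ$, and find a constraint satisfied by all its elements of genus $4$.

\subsection{Basic relations}
For $A\in\{0,1\}^n$, let $R^d_{h,A}\in\sS_{h,n}$ be the compact type part of the degree $d$ graph sum of \cite{PPZ}. Write $|A|=\sum A_i$ and $\psi^b=\prod\psi_i^{b_i}$. We need only the following facts.
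\begin{enumerate}
\item[(P1)] The classes $R^d_{h,A}$ are compatible with relabelling the markings, and $R^d_{h,(A,0)}$ is the forgetful pullback of $R^d_{h,A}$. These are the symmetry and unit axioms of \cite[Section 2]{PPZ}, and they hold as identities of decorated graphs.
\item[(P2)] The ideal $\sP_{g,n}$ is spanned by the classes $\xi_{\Gamma*}(\rho\otimes\gamma)$, where $\gamma$ is arbitrary on all vertices but one, and the remaining vertex carries
\begin{equation}\label{basic1}
\rho=p_*(\psi^bR^d_{h,A}),\qquad 3d>h-1+|A|.
\end{equation}
Here $p$ is a forgetful map, and $b_i\geq1$ for every marking $i$ forgotten by $p$. See \cite[Section 2]{Pix} and \cite[Section 3.5]{PPZ}.
\item[(P3)] The ideals $\sP_{g,n}$ form a system of relations, by \cite[Proposition 1]{Pix} and \cite[Theorem 1]{PPZ}.
\end{enumerate}

We also consider the relations
\begin{equation}\label{basic2}
\rho=p_*(\psi^b\,q^*\tau),\qquad \tau\in\sI_{h,r}\ \text{homogeneous},\quad 2h+r\leq K,
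\end{equation}
where $p$ and $q$ are arbitrary forgetful maps with the same source. We call (\ref{basic1}) and (\ref{basic2}) \emph{basic relations}. Let $\sJ_{g,n}$ be the span of the classes $\xi_{\Gamma*}(\rho\otimes\gamma)$ with $\rho$ basic.

\begin{lem}\label{system}
The collection $\sJ$ is a system of relations and satisfies Theorem \ref{thm1} (a).
\end{lem}

\begin{proof}
Only the first claim needs an argument. Let $\sQ$ be the span of the classes $\xi_{\Gamma*}(\beta\,q^*\tau\otimes\gamma)$, with $\tau$ as in (\ref{basic2}) and $\beta$ a monomial in $\psi$ and $\kappa$ classes. A gluing pullback of $q^*\tau$ is a forgetful pullback of either $\tau$ or a gluing pullback of $\tau$. By the K\"unneth formula, a gluing pullback of $\tau$ is a sum of tensors in which one factor is a relation, on a space with a smaller value of $2h+r$.

Products and gluing pullbacks of decorated strata are computed by passing to common degenerations and multiplying by $\psi$ classes \cite[Appendix A]{GP}. Hence $\sQ$ is a collection of ideals with all the required properties except closure under forgetful pushforward. By the projection formula and base change, the span of all forgetful pushforwards of $\sQ$ is a system. Monomials in $\kappa$ classes are combinations of pushforwards of monomials in $\psi$ classes, so this system is spanned by the classes $\xi_{\Gamma*}(\rho\otimes\gamma)$ with $\rho$ as in (\ref{basic2}). Its sum with $\sP$ is $\sJ$.
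\end{proof}

From now on we extend all coefficients to $\BC$. This does not affect whether $\sJ_{g,n}$ equals $\sI_{g,n}$.

\subsection{Integration over a Torelli fibre}
Let $I\subset\{1,2,3,4\}$ have $h$ elements, and put $V_I=\bigoplus_{i\in I}V_i=H^1(E^I)$. Let $F_n$ be the fibre over $E$ of the Jacobian map $\Mct_{1,n}\to\mathcal M_{1,1}$. For a stable tree $\Gamma$ of genus $h$ whose vertices all have genus $0$ or $1$, consider the smooth projective variety
\[
F_\Gamma=\prod_{g(v)=0}\Mbar_{0,n(v)}\times\prod_{g(v)=1}F_{n(v)}.
\]
A labelling of the genus $1$ vertices by $I$ identifies the Jacobians of the curves parametrized by $F_\Gamma$ with $E^I$. Two markings then give a map $p_i-p_j\colon F_\Gamma\to E^I$. We write $a(p_i-p_j)$ for the pullback of a class $a\in\Lambda^*V_I$.

For a product $\eta$ of such classes and a decorated tree $[\Gamma,\gamma]$, we set
\[
\langle[\Gamma,\gamma],\eta\rangle=\sum_{\text{labellings}}\ \int_{F_\Gamma}\gamma\cdot\eta .
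\]
If $\Gamma$ has a vertex of genus at least $2$, we define the pairing to be $0$. This gives a linear form $\langle-,\eta\rangle$ on $\sS_{h,n}$. For $h\leq1$ it is an integral over $\Mbar_{0,n}$ or $F_n$, so it vanishes on $\sI_{h,n}$. For $h\geq2$ it need not vanish on $\sI_{h,n}$.

Let $\pi$ forget a marking $i\neq0$, and suppose that $\eta$ does not involve $p_i$. The operations $\pi_*$ and $\pi^*$ on decorated trees are computed vertex by vertex on the universal curve, and they preserve the positive vertex genera. Restricting to $F_\Gamma$, we get $\langle\pi_*\alpha,\eta\rangle=\langle\alpha,\eta\rangle$. In the same way we get a string equation. If $b_i=0$ and $a\in\Lambda^kV_I$ with $k\leq2$, then
\begin{equation}\label{string}
\begin{split}
\big\langle\psi^b\pi^*\alpha,\ \eta\cdot a(p_i-p_0)\big\rangle
={}&\mathrm{tr}(a)\,\langle\psi^b\alpha,\eta\rangle\\
&+\sum_{j:\,b_j>0}\big\langle(\psi^b/\psi_j)\,\alpha,\ \eta\cdot a(p_j-p_0)\big\rangle .
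\end{split}
\end{equation}
Here $\mathrm{tr}(a)$ is the integral of $a$ over one curve of the family. It is zero for $k\leq1$ and is given by the symplectic form of $V_I$ for $k=2$. The sum comes from comparing $\psi_j$ with $\pi^*\psi_j$.

\subsection{Bounding the level}
A vector in a finite-dimensional representation of $\Sp(V_I)$ has \emph{level $\leq N$} if it lies in the sum of the irreducible subrepresentations which occur in $V_I^{\otimes j}$ for some $j\leq N$. This property is preserved by sums and by equivariant maps.

Let $R\in\sS_{h,n}$ have degree $d$, with one marking called $0$. Choose integers $b_i,k_i\geq0$ for each marking, with $k_0=0$, and put $w_i=2b_i+k_i$. We consider the multilinear form
\begin{equation}\label{form}
(a_{ij})\ \longmapsto\ \Big\langle\psi^bR,\ \prod_i\prod_{j=1}^{k_i}a_{ij}(p_i-p_0)\Big\rangle,\qquad a_{ij}\in V_I .
\end{equation}

\begin{lem}\label{level}
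Let $h\geq2$ and $r\geq 0$, and put $B=6h+2r$. Assume one of the following:
\begin{enumerate}
\item[(a)] $R=R^d_{h,A}$ with $3d>h-1+|A|$, and $w_i=0$ for at most $r$ markings;
\item[(b)] $R$ is pulled back from a space with at most $r$ markings.
\end{enumerate}
Then the form (\ref{form}) has level $\leq7B$.
\end{lem}

\begin{proof}
Call a marking \emph{special} if $A_i=1$ in case (a), or if it is one of the given markings in case (b). In both cases $R$ is pulled back along the map forgetting the other markings. We use induction on $n$.

Suppose that a non-special marking $i\neq0$ has $w_i\leq2$. If $(b_i,k_i)=(1,0)$, we remove it by the dilaton equation. Otherwise $b_i=0$ and $k_i\leq2$, and we remove it by (\ref{string}). In the $j$-th term of (\ref{string}), the number $w_j$ is replaced by $w_j-2+k_i$, which can be zero only when $w_i=0$. So the number of markings with $w=0$ does not increase. The term with $j=0$ vanishes if $k_i>0$. Since $\mathrm{tr}$ is $\Sp(V_I)$-invariant, the induction hypothesis applies to every term.

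We may therefore assume that $w_i\geq3$ for each non-special $i\neq0$. We also assume that the form is nonzero. A tree with $e$ edges has $\dim F_\Gamma=2h-3+n-e$, so comparing degrees gives
\begin{equation}\label{degree}
\sum_i(w_i-2)+2d=4h-6 .
\end{equation}
In case (a), a marking with $w_i=1$ is special and carries one odd class and no $\psi$ class. By (P1) the form is alternating in the corresponding arguments, so there are at most $\dim V_I=2h$ such markings. In case (b), at most $r+1$ markings have $w_i\leq1$. In either case (\ref{degree}) implies
\[
\sum_{w_i\geq3}(w_i-2)+2d\leq B .
\]
Hence there are at most $B+1$ non-special markings and at most $\max(3d,r)\leq2B$ special ones. By (\ref{degree}), the number of arguments of the form is at most $\sum w_i\leq4h-6+2(3B+1)\leq7B$.
\end{proof}

Now take $g=4$ and markings $0,1,\dots,m$. We identify $V$ with its dual and define
\[
\Phi\colon\sS_{4,m+1}\to V^{\otimes m},\qquad
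\Phi(\alpha)(a_1,\dots,a_m)=\Big\langle\alpha,\ \prod_{j=1}^m a_j(p_j-p_0)\Big\rangle .
\]

\begin{prop}\label{small}
There is an integer $N$, depending only on $K$, with the following property. For all $m$ and all $\alpha\in\sJ_{4,m+1}$ we can write
\begin{equation}\label{decomp}
\Phi(\alpha)=\sum_{|I|\geq2}u_I,
\end{equation}
where $u_I\in V^{\otimes m}$ has level $\leq N$ for the group $\Sp(V_I)$.
\end{prop}

\begin{proof}
We may assume that $\alpha=\xi_{\Gamma*}(\rho\otimes\gamma)$, with $\rho$ a basic relation at a vertex $v$ of genus $h$. Let $u_I$ be the contribution of the labellings which assign the set $I$ to $v$. We evaluate $u_I$ on arguments $a_j$ each of which lies in $V_I$ or in $V_{I^c}$.

For a marking $j$, let $e(j)$ be the half-edge at $v$ which leads to $j$. If $a_j\in V_I$, then $a_j(p_j-p_0)=a_j(p_{e(j)}-p_{e(0)})$ is pulled back from the factor of $v$. If $a_j\in V_{I^c}$, then $a_j(p_j-p_0)$ is pulled back from the other factors. So, once we fix which arguments lie in $V_I$, the form $u_I$ is a product of $\langle\rho,-\rangle$ and a form on copies of $V_{I^c}$. The first factor vanishes if $h\leq1$. If $h\geq2$, it is zero or has the shape (\ref{form}), with $e(0)$ as the marking $0$. For a relation (\ref{basic2}) we conclude by Lemma \ref{level} (b).

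For a relation (\ref{basic1}) we must count the markings with $w_i=0$. Those forgotten by $p$ have $w_i\geq2$. Any other one is a half-edge at $v$ of one of the following kinds:
\begin{itemize}
\item the half-edge $e(0)$;
\item one leading to a branch of positive genus, and there are at most $4-h\leq2$ of these;
\item a leg, or one leading to a branch of genus $0$, all of whose markings $j$ have $a_j\in V_{I^c}$.
\end{itemize}
All the markings $j$ occurring in the last case give the same map to $E^{I^c}$. If there are more than $\dim V_{I^c}\leq4$ of them, the product of their classes vanishes. So Lemma \ref{level} (a) applies with $r=7$.
\end{proof}

\section{Vanishing of cycle classes}\label{Sec2}

\subsection{Overview}
This section proves Theorem \ref{thm2}. The class $\cl(u)$ has a pure Hodge type $(p,p)$, so it vanishes as soon as its image in $\gr_F^p$ does. That image is represented in the local cohomology of the Higgs complex along the closure of $Z$. We describe this complex in coordinates, in a way which allows us to replace $V^{\otimes m}$ by the universal module $\CU$. We then show that its cohomology grows more slowly than $\CU^{\widetilde H}$.

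We write $\overline X=\Mbar_{4,1}$ and $\partial=\overline X\smallsetminus X$. The closure of $Z$ is $\overline Z\simeq\Mbar_{1,1}^4$, and it is transversal to the strata of $\partial$.

\subsection{The Higgs field}
Let $T=(\BC^*)^4$, with standard characters $\epsilon_1,\dots,\epsilon_4$. For a weight $k\in\BZ^4$ we put $|k|=\sum k_i$. Weierstrass equations give
\[
\overline Z=[(\BC^2\smallsetminus0)^4/T].
\]
Let $z_i$ be the local coordinate at the origin of the $i$-th tail for which $dz_i$ is the invariant differential. We give $z_i$ the weight $\epsilon_i$. The coefficients $g_{2,i},g_{3,i}$ and the discriminant $\Delta_i$ then have weights $-4\epsilon_i$, $-6\epsilon_i$ and $-12\epsilon_i$. Let $\sM_k$ be the space of holomorphic functions of weight $-k$ on $(\BC^2\smallsetminus0)^4$, and let $\sM=\bigoplus_k\sM_k$. These functions are polynomials by Hartogs' theorem. Therefore
\begin{equation}\label{gap}
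\sM_0=\BC,\qquad\text{and}\qquad \sM_k\neq0\ \Longrightarrow\ \text{each $k_i$ is $0$ or at least $4$}.
\end{equation}

Let $y$ be the coordinate on the central $\BP^1$. We keep $x_1=0$ and $x_2=1$, let $x_3,x_4$ vary near $x_3^\circ,x_4^\circ$, and smooth the four nodes by the plumbing equations
\[
z_i(y-x_i)=s_i .
\]
The parameter $s_i$ has weight $\epsilon_i$. This presents an analytic neighbourhood of $\overline Z$ in $\overline X$ as the quotient by $T$ of a neighbourhood of $\{s=0,\ x=x^\circ\}$ in $(\BC^2\smallsetminus0)^4\times\BC^4\times\BC^2$. The divisor $\partial$ is given by $\prod\Delta_i=0$. We work on this $T$-torsor.

A differential on a plumbed curve has a Laurent expansion $\sum_n c_{j,n}z_j^n\,dz_j$ on the $j$-th neck. Along $\overline Z$, and hence near it, the four coefficients $c_{j,0}$ trivialize the Hodge bundle $\BE$. Let $v_1,\dots,v_4$ be the dual frame, so that $v_i$ has $c_{j,0}=\delta_{ij}$. It has weight $\epsilon_i$.

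The frame $v_i,v_i^\vee$ identifies the fibres of $\BE\oplus\BE^\vee$ with $V$, compatibly with the decomposition into the planes $V_i$, and identifies $T$ with a maximal torus of $H$. Let $X_{ij}\in\fg$ send $v_i\mapsto v_j^\vee$ and $v_j\mapsto v_i^\vee$, and kill the other basis vectors. These elements commute, and $X_{ij}$ has weight $-\epsilon_i-\epsilon_j$. The Higgs field, that is, the graded Gauss--Manin connection, is
\[
\theta=\sum_{i\leq j}\theta_{ij}X_{ij},
\]
where $\theta_{ij}$ is a section of $\Omega^1_{\overline X}(\log\partial)$ of weight $\epsilon_i+\epsilon_j$. Put
\[
\omega_i=\theta_{ii},\qquad \sigma_i=ds_i+\frac{s_i}{12}\,\frac{d\Delta_i}{\Delta_i}.
\]
The forms $\sigma_i$ vanish on the $T$-orbits. The form $\omega_i$ restricts on $\overline Z$ to the Kodaira--Spencer form of the $i$-th tail, which generates the logarithmic cotangent bundle of $\Mbar_{1,1}$. So $\omega_i,\sigma_i,dx_3,dx_4$ form a frame of $\Omega^1_{\overline X}(\log\partial)$ near $\overline Z$. We expand forms in this frame as power series in $s$. The \emph{order} of a term is its total degree in the $s_i$ and the $\sigma_i$.

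\begin{lem}\label{higgs}
There is a constant $c\neq0$ such that, with $f_{ij}=c/(x_i-x_j)^2$, we have for $i\neq j$
\[
\theta_{ij}=f_{ij}(s_j\sigma_i+s_i\sigma_j)+s_is_j\,df_{ij}+(\text{terms of order}\geq4).
\]
The coefficients of all terms are functions of $x$ with values in $\sM$.
\end{lem}

The leading part is Poincar\'e's classical approximation of the period matrix; see \cite[Chapter III]{Fay}.

\begin{proof}
By homogeneity, the coefficient of each term takes values in some $\sM_k$. The order of the term is $|k|$ if it involves some $\omega_l$, and is $|k|+2$ otherwise. By (\ref{gap}) the order is at least $4$ unless $k=0$. If $k=0$, the term is a function of $x$ times one of $s_j\sigma_i$, $s_i\sigma_j$, $s_is_j\,dx_3$, $s_is_j\,dx_4$. We may compute these functions with the tails held fixed and smooth.

On the central component, $v_i$ is the sum of the principal parts of its Laurent expansions around the points $x_l$. It has no residues, since the necks separate the curve. As $z_l^n\,dz_l=-s_l^{n+1}dy/(y-x_l)^{n+2}$, we obtain
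\[
v_i=-\frac{s_i\,dy}{(y-x_i)^2}+O(|s|^2)
\]
on fixed small circles around the $x_l$. The Kodaira--Spencer class of a variation $(\dot s,\dot x)$ is represented on these circles by the vector fields
\[
\big(\dot x_l+(y-x_l)\,\dot s_l/s_l\big)\,\partial_y .
\]
Up to a universal constant, $\theta_{ij}$ is the pairing of this class with the quadratic differential $v_iv_j$. Taking residues gives $d\big(s_is_j/(x_i-x_j)^2\big)$ plus terms of order at least $3$.
\end{proof}

\subsection{The local complex}
Consider the local cohomology class and the space of principal parts
\[
\delta=\frac{1}{s_1s_2s_3s_4\,(x_3-x_3^\circ)(x_4-x_4^\circ)},\qquad \Pi=\BC[s_1^{-1},\dots,s_4^{-1}]\cdot\delta .
\]
Thus $s_i\delta=0$, and a function of $x$ acts on $\Pi$ by its value at $x^\circ$.

Let $W$ be $V^{\otimes m}$ or $\CU$. The Higgs field defines a differential on
\[
\big(\sM\otimes\Pi\otimes\Lambda^*(\omega,\sigma,dx)\otimes W\big)^T .
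\]
Let $\sC(W)$ be the subcomplex in which a form of degree $j$ is tensored with vectors of $W$ whose weight $\nu$ satisfies $|\nu|=12-2j$. For $u\in W^H$ we put
\[
[u]=\delta\cdot\sigma_1\sigma_2\sigma_3\sigma_4\,dx_3\,dx_4\otimes u\ \in\ \sC^6(W).
\]
It is a cocycle, by Lemma \ref{higgs} and because $X_{ii}u=0$.

\begin{lem}\label{hodge}
Let $u\in(V^{\otimes m})^H$. If $[u]$ is exact in $\sC(V^{\otimes m})$, then $\cl(u)=0$.
\end{lem}

\begin{proof}
We may assume that $m$ is even, since otherwise $u=0$. Put $p=6+m/2$. Let $\DR$ be the logarithmic de Rham complex of Deligne's extension of $\BV^{\otimes m}$ to $\overline X$. We use two standard facts \cite{Saito}. The group $H^{12}(X,\BV^{\otimes m})=\BH^{12}(\DR)$ has a mixed Hodge structure in which $F^q$ is the image of $\BH^{12}(F^q\DR)$. The Gysin map is a morphism of mixed Hodge structures of type $(6,6)$.

An $H$-invariant tensor is a combination of products of the symplectic forms of the $V_i$. It has type $(m/2,m/2)$, and its image in $\gr_F^{m/2}$ is the same tensor written in the frame $v_i,v_i^\vee$. So the image of $\cl$ is pure of type $(p,p)$, and it suffices to prove that $\cl(u)\in F^{p+1}$.

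The local cohomology of a vector bundle along $\overline Z$ is concentrated in degree $6$. Hence any complex $\mathcal K$ of vector bundles has a natural map
\[
H^6\big(\Gamma(\overline X,\CH^6_{\overline Z}\mathcal K)\big)\to\BH^{12}(\mathcal K).
\]
Up to a nonzero constant, $\cl(u)$ is represented by the fundamental class $\delta\,ds_1\cdots ds_4\,dx_3\,dx_4\otimes u$, a section of $\CH^6_{\overline Z}F^p\DR$. By construction $\sC(V^{\otimes m})$ is a subcomplex of $\Gamma(\CH^6_{\overline Z}\,\gr_F^p\DR)$, and the fundamental class maps to $[u]$. If $[u]$ is exact, our class in $\BH^{12}(F^p\DR)$ maps to zero in $\BH^{12}(\gr_F^p\DR)$. It therefore comes from $\BH^{12}(F^{p+1}\DR)$.
\end{proof}

A vector $u\in(V^{\otimes m})^H$ defines an $H$-equivariant map of $\fg$-modules $\CU\to V^{\otimes m}$ with $1\mapsto u$. The induced map of complexes sends $[D]$ to $[Du]$. So Theorem \ref{thm2} follows from Lemma \ref{hodge} and the next statement.

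\begin{prop}\label{exact}
There is a nonzero $D\in\CU^{\widetilde H}$ such that $[D]$ is exact in $\sC(\CU)$.
\end{prop}

\subsection{The dimension count}
We prove Proposition \ref{exact} in four steps. Write
\[
\fm=\fg/\fh=\bigoplus_{i<j}V_i\otimes V_j,\qquad \CR=\mathrm{Sym}(\fm)=\BC[\fm^*].
\]
The Poincar\'e--Birkhoff--Witt filtration satisfies $\gr\,\CU=\CR$. On $\CR$, the element $X_{ii}\in\fh$ acts as a derivation preserving the degree. For $i\neq j$, the element $X_{ij}$ acts by multiplication.

\subsubsection*{Step 1: Pass to a graded complex}
For a monomial in $\Pi\otimes\Lambda^*(\sigma,dx)$, let $t$ be the degree of the monomial in $s^{-1}$ which multiplies $\delta$. Let $\ell_\sigma\leq4$ and $\ell_x\leq2$ be the numbers of forms $\sigma_i$ and $dx_i$ which do \emph{not} occur in it. Multiply this monomial by an element of $\sM_k$ and by $q$ of the forms $\omega_i$. The result has form degree $6-\ell_\sigma-\ell_x+q$ and total weight $2q-|k|-t-\ell_\sigma$. So the condition defining $\sC(\CU)$ reads
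\begin{equation}\label{strand}
|k|+t=\ell_\sigma+2\ell_x .
\end{equation}
In particular $|k|\leq8$. By (\ref{gap}), only finitely many $k$ occur, and each of them has a zero coordinate.

We filter $\sC(\CU)$ increasingly by the non-negative integer
\[
2\cdot(\text{degree in }\CU)+t+\ell_\sigma,
\]
and denote the steps by $\sC_{\leq n}$. By Lemma \ref{higgs} these are subcomplexes, and the terms of order $\geq4$ act as zero on the associated graded complex. Thus
\[
\gr\,\sC(\CU)=\bigoplus_k\sM_k\otimes L_k .
\]
Here $L_k$ is the part of $\Pi\otimes\Lambda^*(\omega,\sigma,dx)\otimes\CR$ which has weight $k$ and satisfies (\ref{strand}). Its differential is $\theta_0+\theta_1$, where
\[
\theta_0=\sum_i\omega_iX_{ii},\qquad
\theta_1=\sum_{i<j}\big(f_{ij}(s_j\sigma_i+s_i\sigma_j)+s_is_j\,df_{ij}\big)X_{ij}.
\]
This is a complex of graded $\CR^H$-modules, with the degrees of $\CR^H$ doubled.

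\subsubsection*{Step 2: Rewrite it on $(\BP^1)^4$}
Let $H_-\subset H$ be the unipotent group whose Lie algebra is spanned by the $X_{ii}$, and let $Y=H/TH_-=(\BP^1)^4$. Sending $\varphi\in\CR$ to the function $(\zeta,h)\mapsto \varphi(h^{-1}\zeta)$ gives an isomorphism
\[
\CR\simeq\BC[\fm^*\times H]^H .
\]
Under it, the action of $H$ on $\CR$ becomes right translation. Hence $\theta_0$ becomes the relative de Rham differential of $H\to H/H_-$.

The fibres of this map are affine spaces, and $H$ is affine. So the weight $\nu$ part of the relative de Rham complex is a resolution of the line bundle $\CO_Y(-\nu)$ by sheaves without higher cohomology. For $i<j$, the function $\mu_{ij}(\zeta,h)=X_{ij}(h^{-1}\zeta)$ is invariant under $H_-$. It defines a section of $\CO(\epsilon_i+\epsilon_j)$ on $\fm^*\times Y$, and multiplication by it commutes with the de Rham differential. We conclude that
\begin{equation}\label{hyper}
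H^6(L_k)=\BH^0(\fm^*\times Y,\CC_k)^H
\end{equation}
for the following bounded complex $\CC_k$ of vector bundles. Each monomial of $\Pi\otimes\Lambda^*(\sigma,dx)$ satisfying (\ref{strand}) contributes the line bundle $\CO(\nu-k)$, where $\nu$ is its weight. This bundle is placed in \emph{homological} degree $\ell=\ell_\sigma+\ell_x$. The differential is $\theta_1$ with $X_{ij}$ replaced by $\mu_{ij}$.

The monomials in $\delta\cdot\Lambda^*(dx)$ span a subcomplex $\CC_k'$. Its terms are sums of copies of $\CO(-1-k_1,\dots,-1-k_4)$. They have no cohomology, because some $k_i$ is zero. So we may replace $\CC_k$ by $\CC_k/\CC_k'$ in (\ref{hyper}).

\subsubsection*{Step 3: Locate the homology}
For $\mu=(\mu_{ij})\in\BC^6$, consider the quadratic form
\[
Q(s)=\sum_{i<j}\mu_{ij}f_{ij}(x)\,s_is_j .
\]
It and its derivatives in $x$ will be evaluated at $x^\circ$. Let $C(\mu)$ be the Koszul complex of the six operators $\partial Q/\partial s_i$, $\partial Q/\partial x_3$, $\partial Q/\partial x_4$ on $\Pi$, and let $C'=\delta\cdot\Lambda^*(dx)$. Each fibre of $\CC_k/\CC_k'$ is the direct summand of $C(\mu)/C'$ cut out by (\ref{strand}). Define $T$-stable closed subsets of $\BC^6$ by
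\begin{gather*}
\Sigma_0=\Sigma_1=\{0\},\qquad \Sigma_2=\{\mathrm{rk}\,Q\leq2\},\\
\Sigma_3=\{\det Q=\partial_{x_4}\det Q=0\},\qquad \Sigma_\ell=\{\det Q=0\}\quad(\ell\geq4).
\end{gather*}

\begin{lem}\label{koszul}
If $\mu\notin\Sigma_\ell$, then $H_\ell(C(\mu)/C')=0$. Moreover $\Sigma_\ell$ has codimension at least $5-\ell$.
\end{lem}

\begin{proof}
Let $r=\mathrm{rk}\,Q$. After a linear change of the variables $s$, we have $Q=s_1^2+\dots+s_r^2$. Multiplication by $s_i$ is surjective on $\Pi$. So $C(\mu)$ is quasi-isomorphic to its subcomplex
\[
\BC[s_{r+1}^{-1},\dots,s_4^{-1}]\cdot\delta\otimes\Lambda^*(\sigma_{r+1},\dots,\sigma_4,dx),
\]
which lies in homological degrees $\geq r$. If $r=4$, this subcomplex is $C'$, and the first claim follows for $\ell\geq4$.

For $\ell\leq3$ we have $H_\ell(C(\mu)/C')=H_\ell(C(\mu))$, and this vanishes when $\ell<r$. A nonzero quadratic form without square terms has rank at least $2$. This proves the claim for $\ell\leq2$. It remains to treat $\ell=r=3$ with $\partial_{x_4}\det Q\neq0$. In this case $\partial Q/\partial x_4$ is nonzero on the kernel of $Q$. It therefore acts surjectively on $\BC[s_4^{-1}]\cdot\delta$, and $H_3=0$.

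We turn to the codimensions, using the original variables. A form of rank $\leq2$ without square terms is a product of two linear forms in disjoint sets of variables. Hence $\dim\Sigma_2\leq3$. Next, up to a nonzero constant,
\[
\det Q=y_1^2+y_2^2+y_3^2-2y_1y_2-2y_1y_3-2y_2y_3,
\]
where
\[
y_1=\mu_{12}\mu_{34}f_{12}f_{34},\quad y_2=\mu_{13}\mu_{24}f_{13}f_{24},\quad y_3=\mu_{14}\mu_{23}f_{14}f_{23}.
\]
This is an irreducible quadric in the $y_i$, and all fibres of $\mu\mapsto(y_1,y_2,y_3)$ have dimension $3$. The logarithmic derivatives of $y_1,y_2,y_3$ with respect to $x_4$ are
\[
\frac{2}{x_3-x_4},\qquad\frac{2}{x_2-x_4},\qquad\frac{2}{x_1-x_4}.
\]
They are distinct. Comparing the coefficients of the $y_i^2$, we see that $\partial_{x_4}\det Q$ is not a multiple of $\det Q$. So $\Sigma_3$ has codimension $2$, and $\Sigma_\ell$ has codimension $1$ for $\ell\geq4$.
\end{proof}

\subsubsection*{Step 4: Compare the growth}
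For fixed $h\in H$, the map $\fm^*\to\BC^6$ given by the $\mu_{ij}$ is linear and surjective. So the locus in $\fm^*\times Y$ where $\mu\in\Sigma_\ell$ has codimension at least $5-\ell$. Over a dense open subset of $\fm^*$, its fibres have dimension less than $\ell$; for $\ell=0$ this means that they are empty. By Lemma \ref{koszul}, this locus contains the support of the homology sheaf $\CH_\ell(\CC_k/\CC_k')$. Hence the $\ell$-th higher direct image of $\CH_\ell$ on $\fm^*$ vanishes generically, for every $\ell$. The hypercohomology spectral sequence shows that
\[
\BH^0(\fm^*\times Y,\CC_k/\CC_k')
\]
is a finitely generated torsion $\CR$-module.

Its support is a proper closed $H$-stable subset of $\fm^*$. The representation $\fm^*$ is orthogonal, so its general orbit is closed \cite{Luna}. Invariant functions separate disjoint closed invariant subsets. Therefore a nonzero element of $\CR^H$ annihilates this module. Let $d$ be the Krull dimension of $\CR^H$. By (\ref{hyper}), each $H^6(L_k)$ is a finitely generated graded $\CR^H$-module of dimension at most $d-1$. It follows that
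\[
\dim H^6(\sC_{\leq n})\ \leq\ \sum_{j\leq n}\dim H^6\big(\gr_j\,\sC(\CU)\big)=O(n^{d-1}).
\]

On the other hand, $\CR^{\widetilde H}$ also has Krull dimension $d$. So the elements $D\in\CU^{\widetilde H}$ of degree at most $n/2$ form a space whose dimension is at least a positive multiple of $n^d$. For large $n$, the linear map $D\mapsto[D]\in H^6(\sC_{\leq n})$ has a nonzero kernel. This proves Proposition \ref{exact}, and with it Theorem \ref{thm2}. \qed

\section{New relations and further discussions}

\subsection{Genus four}
Let $N$ be as in Proposition \ref{small}. We first find a tensor which is killed by $\cl$ and violates the conclusion of that proposition.

\begin{lem}\label{large}
For some $m$ there is a vector $u\in(V^{\otimes m})^{\widetilde H}$ with $\cl(u)=0$ which is not a sum of the form (\ref{decomp}).
\end{lem}

\begin{proof}
For $|I|\geq2$, let $C_I$ be the Casimir element of $\mathfrak{sp}(V_I)$. It commutes with $H$. Only finitely many irreducible representations have level $\leq N$, so there is a nonzero polynomial $P_I$ such that $P_I(C_I)$ kills every vector of level $\leq N$. The symbol of $C_I$ in $\CR$ is a nonzero quadratic form, because $|I|\geq2$. Hence $P_I(C_I)\neq0$ in $\CU^H$.

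Since $\gr\,\CU^H=\CR^H$, the algebra $\CU^H$ is a Noetherian domain. By the Ore condition, the finitely many left ideals $\CU^HP_I(C_I)$ have a common nonzero element $D'$. Suppose that an $H$-invariant vector is a sum as in (\ref{decomp}). Projecting onto the $H$-invariants, we may take each summand to be $H$-invariant and still killed by $P_I(C_I)$. So the vector is killed by $D'$.

Let $D$ be given by Theorem \ref{thm2}. Then $D'D$ is a nonzero element of $\CU$, which is the space of distributions at the base point of the affine variety $G/\widetilde H$. So $D'D$ acts nontrivially on some function in $\BC[G]^{\widetilde H}$, where $G$ acts by right translation. Every irreducible constituent of $\BC[G]$ embeds in a tensor power of $V$. Hence $D'Du_0\neq0$ for some $m$ and some $u_0\in(V^{\otimes m})^{\widetilde H}$. We take $u=Du_0$.
\end{proof}

\begin{lem}\label{realize}
If $u\in(V^{\otimes m})^{\widetilde H}$ and $\cl(u)=0$, then $u=\Phi(\alpha)$ for some $\alpha\in\sI_{4,m+1}$.
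\end{lem}

\begin{proof}
Let $\CJ^m$ be the $m$-th fibre power of the universal Jacobian over $X$, and let $\CJ^m_Z$ be its restriction to $Z$. Multiplication by integers on the $m$ factors splits the Leray spectral sequences canonically \cite{Del}. In particular, $H^j(X,\BV^{\otimes m})$ is a direct summand of $H^{j+m}(\CJ^m)$, and likewise over $Z$. The Gysin map respects these splittings. Thus $u$ lifts to a class $\widetilde u\in H^m(\CJ_Z^m)$ whose pushforward to $\CJ^m$ vanishes. By the first fundamental theorem for $H$, the class $\widetilde u$ is a polynomial in the first Chern classes of the Poincar\'e bundles of the four tails, pulled back from pairs of factors.

Let $f\colon\Mct_{4,m+1}\to X$ forget the markings $1,\dots,m$. Let $\mathrm{aj}\colon\Mct_{4,m+1}\to\CJ^m$ have components $p_j-p_0$. Since $f$ is flat, pulling back along $\mathrm{aj}$ shows that
\begin{equation}\label{newrel}
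\mathrm{aj}^*\widetilde u\cap[f^{-1}(Z)]
\end{equation}
has zero class in $H^*(\Mct_{4,m+1})$.

The cycle $[f^{-1}(Z)]$ is a sum over the ways of distributing the markings among the central component and the four tails. Each summand lives on a product of one moduli space of genus $0$ and four of genus $1$, and is the pullback of a point of $\Mbar_{0,5}$. On such a product, the Poincar\'e classes become divisor classes on the genus $1$ factors, and these are tautological \cite{AC}. So (\ref{newrel}) is represented by a relation $\alpha$ all of whose trees have vertices of genus $\leq1$.

Let $C\in Z$ be the curve whose four tails are all $E$. By definition, $\Phi(\alpha)$ is computed by integrating over $f^{-1}(C)$ and summing over the $24$ labellings of the tails. The integrand is pulled back from $C^m$, and $[f^{-1}(C)]$ pushes forward to $[C^m]$. The intersection form on $H^1(C)=V$ is the symplectic form, and $u$ is invariant under $S_4$. Hence $\Phi(\alpha)=\pm24\,u$, and we rescale $\alpha$.
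\end{proof}

By Lemmas \ref{large} and \ref{realize} and Proposition \ref{small}, there is an integer $n_0$ and a relation
\begin{equation}\label{seed}
\alpha\in\sI_{4,n_0}\smallsetminus\sJ_{4,n_0}.
\end{equation}

\subsection{Proof of Theorem \ref{thm1}}
Part (a) is Lemma \ref{system}. For part (b) we propagate (\ref{seed}) along the tautological maps, as is done for other classes in \cite{CLS,CKP}.

Let $\pi$ forget the last marking. For $\beta\in\sS_{g,n}$ we have
\[
\pi_*(\psi_{n+1}\,\pi^*\beta)=(2g-2+n)\,\beta .
\]
So $\sJ_{g,n}\neq\sI_{g,n}$ implies $\sJ_{g,n+1}\neq\sI_{g,n+1}$. We may therefore assume $n_0\geq2$. It suffices to treat the pairs $(g,n_0)$ for all $g>4$, and the pairs $(g,0)$ for all large $g$.

For $g>4$, consider the gluing map
\[
\xi\colon\Mct_{4,n_0}\times\Mct_{g-4,2}\to\Mct_{g,n_0}.
\]
Both sides of the node carry markings, so no curve has two nodes of this type. Hence
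\[
\xi^*\xi_*(\alpha\otimes1)=-\psi\alpha\otimes1-\alpha\otimes\psi',
\]
where $\psi,\psi'$ are the cotangent classes at the node. The class $\psi'$ is nonzero in $H^2(\Mct_{g-4,2})$, since it has positive degree on the fibres of the map forgetting its marking. Choose a linear form on $\sS_{g-4,2}$ which factors through $H^2$ and sends $\psi'$ to $-1$. It vanishes on $\sJ_{g-4,2}$, and applying it to the second factor above gives $\alpha$. So the relation $\xi_*(\alpha\otimes1)$ does not lie in $\sJ_{g,n_0}$.

For large $g$, write $g-4=h_1+\dots+h_{n_0}$ with distinct integers $h_i\geq5$. Consider
\[
\xi\colon\Mct_{4,n_0}\times\prod_i\Mct_{h_i,1}\to\Mct_g .
\]
When the $n_0$ tails are smooth, they are exactly the components of genus at least $5$, and the curve has only one decomposition of this type. So, modulo trees in which some tail degenerates,
\[
\xi^*\xi_*(\alpha\otimes1)=\alpha\cdot\prod_i(-\psi_i-\psi_i').
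\]
The class $\psi_i'$ is nonzero in $H^2(\mathcal M_{h_i,1})$. On each tail we apply a linear form which factors through this group and sends $\psi_i'$ to $-1$. This again recovers $\alpha$, so $\xi_*(\alpha\otimes1)\notin\sJ_{g,0}$. \qed

\subsection{Further discussions}
The operator $D$ comes from a comparison of growth rates. We do not obtain a formula for it, or the least $n$ with $\sP_{4,n}\neq\sI_{4,n}$.

Four tails are needed in Lemma \ref{koszul}, where the variation of their cross-ratio makes $\Sigma_3$ of codimension $2$. With three tails, $\det Q$ is a monomial in the $\mu_{ij}$, and its zero locus does not move. The method therefore says nothing about Question \ref{Q} in genus $2$ or $3$.

Finally, Lemma \ref{hodge} is Hodge-theoretic, and we do not know whether the classes (\ref{newrel}) vanish modulo rational equivalence. Theorem \ref{thm1} gives the following alternative for each $g\geq4$. Either Question \ref{Q} also has a negative answer for the relations in the Chow ring, or the cycle class map on the tautological ring of $\Mct_{g,n}$ fails to be injective for all large $n$.

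\end{document}
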